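\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\iRe}{Re}
\DeclareMathOperator{\iIm}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\allowdisplaybreaks
\begin{document}

\title[Blow-up of the critical Lebesgue norm]{Blow-up of the critical Lebesgue norm for defocusing energy-supercritical NLS and data-independent criteria below scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Escauriaza--Seregin--\v{S}ver\'ak theorem for the defocusing nonlinear Schr\"odinger equation on $\R^3$ with any energy-supercritical power: a radial solution which stays bounded in the scale-invariant Lebesgue space is global and scatters. No bound on derivatives is assumed after the initial time, and the scattering norm obeys a single exponential estimate. The result holds in every critical Lorentz space with finite second index. Known blow-up solutions show that it fails in the weak Lebesgue space.

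As a consequence, every smooth radial blow-up solution is unbounded in a fixed Orlicz space lying below scaling. The main ingredient is an inequality of Caccioppoli type, which recovers scale-invariant bounds on the local energy from a bound on the modulus of the solution.
\end{abstract}

\maketitle

\section{Introduction}

Fix a real number $p>5$. This paper concerns radial solutions of the defocusing energy-supercritical nonlinear Schr\"odinger (NLS) equation
\begin{align}\label{nls}
\left\lbrace\begin{array}{rl} iu_t+\Delta u&=|u|^{p-1}u,\quad (t,x)\in [0,T_+)\times\R^3,\\
u|_{t=0}&=u_0\in \dot H^{s_c}(\R^3),\end{array}\right.
\end{align}
where $[0,T_+)$ is the maximal forward interval of existence. Throughout, we write
\begin{align*}
a=\frac{2}{p-1}\in\Big(0,\frac12\Big),\qquad s_c=\frac32-a,\qquad q=\frac3a,\qquad q_*=\frac5a .
\end{align*}
The rescaling $u\mapsto R^au(R^2t,Rx)$ preserves the equation and the norms of $\dot H^{s_c}_x$, $L^q_x$ and $L^{q_*}_{t,x}$. For the nonlinearity $|u|^6u$ these spaces are $\dot H_x^{7/6}$, $L_x^9$ and $L^{15}_{t,x}$. Conservation of mass and energy controls $H^1\cap L^{p+1}$, which falls short of scaling because $1<s_c$ and $p+1<q$.

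Supercritical defocusing equations are now known to develop singularities. The first examples, in dimensions $d\geq5$, are due to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} have recently obtained radial, asymptotically self-similar blow-up for \eqref{nls} with $p=27$. One would therefore like to know which features all singularities share.

The known criteria involve $L^2$-based Sobolev norms. Boundedness in $\dot H^{s_c}$ was shown to imply scattering by Killip and Visan \cite{KV} in high dimensions, by Miao, Murphy and Zheng \cite{MMZ} in dimension four, and by Murphy \cite{M} for radial solutions of \eqref{nls}. For $p=7$, Bulut \cite{Bu} made the last result quantitative. She deduced that a bound in $\dot H^{s_c-\delta}$ is enough, when $\delta$ is small in terms of that bound and of the data.

For the Navier--Stokes equations the corresponding criterion needs no derivatives: by the theorem of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}, the critical Lebesgue norm is unbounded at a singularity. See \cite{P} for Lorentz spaces and \cite{T2} for a quantitative form. These results rest on parabolic smoothing. The Schr\"odinger group, by contrast, is not even bounded on $L^q$, and a bound in $L^q$ says nothing about the oscillation of $u$. Merle and Rapha\"el \cite{MR} proved that the critical Lebesgue norm blows up for radial focusing problems with $0<s_c<1$, where the energy lies above scaling. We know of no such result for $s_c>1$.

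Our main theorem provides one. Here $L^{q,\ell}$ is the Lorentz space, so that $L^{q,q}=L^q$ and $\dot H^{s_c}\subset L^{q,2}$.

\begin{theorem}\label{thm}
For each $p>5$ and $2\leq\ell<\infty$ there is $C>0$ with the following property. Let $u$ be a radial solution of \eqref{nls}, let $T<T_+$ and $E\geq1$, and suppose that
\begin{align*}
\norm{u_0}_{\dot H^{s_c}}\leq E,\qquad \sup_{0\leq t\leq T}\norm{u(t)}_{L^{q,\ell}(\R^3)}\leq E .
\end{align*}
Then
\begin{align}\label{main1}
\norm{u}_{L^{q_*}_{t,x}([0,T]\times\R^3)}\leq\exp(CE^C).
\end{align}
If in addition $u_0\in H^2$, then
\begin{align}\label{main2}
\norm{u}_{L^{\infty}_{t,x}([0,T]\times\R^3)}\leq\exp(CE^C)\norm{u_0}_{H^2}.
\end{align}
In particular, a radial solution with $\sup_{t<T_+}\norm{u(t)}_{L^q}<\infty$ has $T_+=\infty$ and scatters in $\dot H^{s_c}$.
\end{theorem}

By a \emph{solution} we mean a function which lies in $C_t\dot H_x^{s_c}\cap L^{q_*}_{t,x}$ on compact time intervals and satisfies Duhamel's formula. Negative times are handled by time reversal.

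By Sobolev embedding, Theorem \ref{thm} contains the supercritical case of \cite{M} and the exponential bound of \cite{Bu}. The restriction $\ell<\infty$ cannot be removed in general: we check in Remark \ref{rem-sharp} that the blow-up solutions of \cite{BCGS} are bounded in $L^{q,\infty}$. Radial symmetry is essential to our proof, and we do not settle the Lebesgue criterion for general data.

The Morawetz and local mass estimates used in \cite{B,T1,Bu} require scale-invariant control of $\nabla u$ on balls. Such control is immediate from a bound in $\dot H^{s_c}$. Our main tool shows that it also follows from a weak bound on $|u|$.

\begin{proposition}\label{prop}
For each $p>5$ there is $C>0$ with the following property. Let $u$ be a radial solution of \eqref{nls}, let $T<T_+$ and $K\geq2$, and suppose that
\begin{align}\label{hypK}
\norm{u_0}_{\dot H^{s_c}}\leq K,\qquad \sup_{0\leq t\leq T}\norm{u(t)}_{L^{q,\infty}(\R^3)}\leq K .
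\end{align}
Then, for all $t\in[0,T]$, $R>0$ and $x\neq0$,
\begin{align*}
\int_{B(0,R)}|\nabla u(t)|^2\leq K^CR^{1-2a},\qquad |u(t,x)|\leq K^C|x|^{-a}.
\end{align*}
\end{proposition}

To prove this we localize the pseudoconformal law of Ginibre and Velo \cite{GV} to a ball. Its initial value contains no derivatives, but the flux through the boundary costs $3/2$ derivatives, more than the quantity being estimated. Outgoing waves need not obey a bound of this strength, since the core of the solution may radiate at arbitrarily high frequency. However, they contribute to the flux with a favorable sign. Incoming waves come from the data or are produced at comparable or larger radii, and we show that they gain slightly more than the missing half derivative. Decompositions into incoming and outgoing waves were used to gain regularity for minimal blow-up solutions in \cite{KTV}.

Given Proposition \ref{prop}, we trace each point of concentration back in time along a chain of such points, in the spirit of Tao's argument for Navier--Stokes \cite{T2}. We then bound the range of scales in a chain by Bourgain's combination of Morawetz and local mass estimates \cite{B,T1}.

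The quantitative form of Theorem \ref{thm} yields criteria below scaling. In the first of them the function space does not depend on the solution. The second is a Lebesgue version of the criterion in \cite{Bu}, with a polynomial threshold.

\begin{corollary}\label{cor1}
For each $p>5$ there are $\gamma,C>0$ such that a solution with radial data $u_0\in H^2$ has $T_+=\infty$ and scatters if either of the following holds:
\begin{enumerate}
\item[(i)] $\displaystyle\sup_{t<T_+}\int_{\R^3}\frac{|u(t,x)|^q}{\log^{\gamma}(e+|u(t,x)|)}\,dx<\infty$;
\item[(ii)] $\norm{u_0}_{H^2}+\sup_{t<T_+}\norm{u(t)}_{L^{q-\delta}}\leq E$ for some $E\geq2$ and $0<\delta\leq E^{-C}$.
\end{enumerate}
\end{corollary}

We also obtain rates of blow-up.

\begin{corollary}\label{cor2}
For each $p>5$ there is $c>0$ such that, if $u_0\in H^2$ is radial and $T_+<\infty$, then
\begin{align*}
\sup_{0\leq s\leq t}\norm{u(s)}_{L^q}\geq|\log(T_+-t)|^{c}
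\end{align*}
for all $t$ close to $T_+$. If moreover $u$ stays bounded in $L^{q,\infty}$, then
\begin{align*}
\liminf_{t\nearrow T_+}\ \norm{u(t)}_{L^q}\,|\log(T_+-t)|^{-1/q}>0 .
\end{align*}
\end{corollary}

Corollary \ref{cor1}(i) and the second part of Corollary \ref{cor2} are modeled on results of Barker and Prange for Navier--Stokes \cite{BP1,BP2}. For $p=27$, Remark \ref{rem-sharp} shows that the exponent $1/q$ is attained, that (i) fails for $\gamma>1$, and that no fixed $\delta>0$ works in (ii).

\subsection*{Outline of the paper}
Section \ref{sec2} collects standard estimates and reduces the equation to the line. Proposition \ref{prop} is proved in Section \ref{sec3} and Theorem \ref{thm} in Section \ref{sec4}. Section \ref{sec5} treats the corollaries and their sharpness.

\section{Preliminaries and linear estimates}\label{sec2}

Constants $C$ and implicit constants depend only on $p$, unless stated otherwise, and may change from line to line. Since $K\geq2$, they can be absorbed into powers of $K$. Sums over $N$, $L$ and $R$ are taken over powers of $2$. We fix $\varphi\in C_c^\infty((1/2,2))$ with $\sum_N\varphi(\xi/N)=1$ for $\xi>0$. We also fix a real function $\zeta\in C_c^\infty((1,2))$ with $\int\zeta^2=1$, and put
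\begin{align*}
\chi(r)=\int_{|r|}^\infty\zeta(y)^2\,dy .
\end{align*}
The Lorentz quasinorm is
\begin{align*}
\norm{g}_{L^{q,\ell}}=\big\lVert\lambda\,|\{|g|>\lambda\}|^{1/q}\big\rVert_{L^\ell((0,\infty),\,d\lambda/\lambda)} .
\end{align*}
Under \eqref{hypK}, for $0<b<q$ and measurable $S\subset\R^3$,
\begin{align}\label{weak}
\int_S|u(t)|^b\lesssim_b K^b|S|^{1-b/q},\qquad\text{so}\qquad \int_0^R|u(t,r)|^br^2\,dr\lesssim_b K^bR^{3-ab}.
\end{align}

\subsection{Local theory}
We use the following standard facts; see \cite{CW,C,M}.
\begin{enumerate}
\item[(a)] Each $u_0\in\dot H^{s_c}$ generates a unique maximal solution. If $u\in L^{q_*}([0,T_+)\times\R^3)$, then $T_+=\infty$ and $u$ scatters in $\dot H^{s_c}$.
\item[(b)] If $u_{0,n}\to u_0$ in $\dot H^{s_c}$ and $T<T_+$, then for large $n$ the corresponding solutions exist on $[0,T]$, and they converge to $u$ in $C_t\dot H_x^{s_c}\cap L^{q_*}_{t,x}$ on this interval.
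\item[(c)] If $u_0\in H^2$, then $u\in C([0,T_+);H^2)$, and mass and energy are conserved. If also $T_+<\infty$, then $u$ is unbounded on $[0,T_+)\times\R^3$.
\end{enumerate}
By (b), (c) and the embedding $\dot H^{s_c}\subset L^{q,2}$, it suffices to prove Proposition \ref{prop} and \eqref{main1} for radial $u\in C([0,T];H^2)$. We assume this regularity from now on. The last assertion of Theorem \ref{thm} follows from \eqref{main1} and (a).

\subsection{Reduction to the line}
Define the odd function $\psi(t,r)=r\,u(t,|r|)$, $r\in\R$. The map $u\mapsto\psi$ is a constant multiple of an isometry on each $\dot H^s$, and
\begin{align}\label{line}
i\psi_t+\psi_{rr}=f,\qquad f=V\psi,\qquad V=|u|^{p-1}=|r|^{1-p}|\psi|^{p-1}.
\end{align}
We write $\psi_0=\psi(0)$ and $\psi_{\lin}=e^{it\partial_r^2}\psi_0$. Since $|\psi_r|^2=r^2|u_r|^2+\partial_r(r|u|^2)$,
\begin{align}\label{equiv}
\int_0^R|\psi_r|^2\,dr=\frac1{4\pi}\int_{B(0,R)}|\nabla u|^2+R|u(t,R)|^2 .
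\end{align}
As $0<s_c-1<1/2$, Sobolev embedding on $\R$ and H\"older's inequality give
\begin{align}\label{sob}
\int_0^R|g'|^2\,dr\lesssim R^{1-2a}\norm{g}_{\dot H^{s_c}(\R)}^2 .
\end{align}
We need the one-dimensional Strichartz and local smoothing estimates \cite{C,KPV},
\begin{align}\label{linear}
\norm{e^{it\partial_r^2}g}_{L_t^4L_r^\infty}+\norm{|\partial_r|^{1/2}e^{it\partial_r^2}g}_{L^\infty_rL^2_t}\lesssim\norm{g}_{L^2}.
\end{align}
By duality, the first of these implies that for every interval $J$,
\begin{align}\label{dual}
\Big\lVert\int_Je^{i\sigma\partial_r^2}g(\sigma)\,d\sigma\Big\rVert_{L^2}\lesssim|J|^{3/4}\sup_{\sigma\in J}\norm{g(\sigma)}_{L^1}.
\end{align}

\subsection{Local mass and Morawetz estimates}
Put $M(t,R)=\norm{\chi(|x|/R)u(t)}_{L^2(\R^3)}$. Local conservation of mass gives
\begin{align}\label{mass0}
|\partial_tM(t,R)|\lesssim R^{-1}\norm{\nabla u(t)}_{L^2(B(0,2R))}.
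\end{align}
The Lin--Strauss identity \cite{LS}, localized as in \cite{B} by means of the vector field $\chi(|x|/R)x/|x|$, gives for every interval $I\subset[0,T]$
\begin{align}\label{mor0}
\int_I\int_{B(0,R)}\frac{|u|^{p+1}}{|x|}&\lesssim\sup_{t\in I}\int_{B(0,2R)}|u||\nabla u|\\
\nonumber&\qquad+\int_I\int_{B(0,2R)}\Big(\frac{|\nabla u|^2+|u|^{p+1}}{R}+\frac{|u|^2}{R^3}\Big).
\end{align}

\section{Proof of Proposition \ref{prop}}\label{sec3}

Assume \eqref{hypK} and set
\begin{align*}
\cE=1+\sup_{0\leq t\leq T}\ \sup_{R>0}\ R^{2a-1}\int_0^R|\psi_r(t,r)|^2\,dr .
\end{align*}
This is finite by \eqref{sob}. Both $\cE$ and \eqref{hypK} are unchanged by rescaling. In view of \eqref{equiv}, our task is to show that
\begin{align}\label{goal}
\cE\leq K^C .
\end{align}

\subsection{Regularity of incoming waves}
Let $P_-$ be the Fourier projection on $\R$ to $\xi<0$, and let $P_N^-$ be the multiplier with symbol $\varphi(-\xi/N)$. In the region $r>0$, these frequencies move toward the origin.

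\begin{lemma}\label{lem-in}
Let $\beta=\min\{\frac1{28},\frac12-a\}$ and $\omega\in C_c^\infty((1,2))$. For every $\Lambda\geq1$ and every interval $J\subset[0,T]$ with $|J|\leq1$,
\begin{align*}
\norm{P_-(\omega\psi)}_{L^2(J;H^{3/2}(\R))}\lesssim_\omega K\Lambda^{3/2}+K^p\cE^{1/2}\Lambda^{-\beta}.
\end{align*}
\end{lemma}

\begin{proof}
The main step is to show that, for $N\geq8$,
\begin{align}\label{in1}
\norm{P_N^-\psi}_{L^2(J\times(1,2))}\lesssim K^p\cE^{1/2}N^{-3/2-\beta}.
\end{align}
We use Duhamel's formula
\begin{align}\label{duh}
\psi(t)=\psi_{\lin}(t)-i\int_0^te^{i\sigma\partial_r^2}f(t-\sigma)\,d\sigma .
\end{align}
By local smoothing \eqref{linear}, the term $\psi_{\lin}$ contributes $O(KN^{-1/2-s_c})=O(KN^{a-2})$ to \eqref{in1}, which is acceptable. We estimate the integral at each fixed $t$.

For $L=1,2,4,\dots$ let $J_L=\{\sigma\in[0,t]:L\leq1+N\sigma<2L\}$, so that $|J_L|\leq L/N$. Choose $\eta\in C_c^\infty((1/4,32))$ equal to $1$ on $[1/2,16]$. For $\sigma\in J_L$, split
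\begin{align*}
f(t-\sigma,y)=g+\tilde g,\qquad g=\eta(y/L)f(t-\sigma,y).
\end{align*}

We begin with $\tilde g$. The kernel of $P_N^-e^{i\sigma\partial_r^2}$ is
\begin{align*}
k(r,y)=\frac1{2\pi}\int e^{i(r-y)\xi-i\sigma\xi^2}\varphi(-\xi/N)\,d\xi .
\end{align*}
The phase has derivative $r+2\sigma|\xi|-y$, and $r+2\sigma|\xi|\in[L,8L]$ when $r\in[1,2]$. For $y\notin[L/2,16L]$ this derivative therefore has size $\gtrsim L+|y|$, while the second derivative is $O(L/N)$. Repeated integration by parts shows that $\tilde k(y)=k(r,y)(1-\eta(y/L))$ satisfies
\begin{align*}
|\tilde k(y)|+|\tilde k'(y)|\lesssim N^{-10}(L+|y|)^{-10}.
\end{align*}
Now $f$ is odd, and \eqref{weak} with $b=p$ gives
\begin{align}\label{fL1}
\int_0^Ry|f|\,dy\lesssim K^pR^{1-a}.
\end{align}
Hence, for $r\in[1,2]$,
\begin{align*}
|P_N^-e^{i\sigma\partial_r^2}\tilde g(r)|&=\Big|\int_0^\infty\big(\tilde k(y)-\tilde k(-y)\big)f\,dy\Big|\\
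&\lesssim N^{-10}\int_0^\infty\frac{y|f|\,dy}{(L+y)^{10}}\lesssim K^pN^{-10}L^{-9}.
\end{align*}
After integration over $J_L$ and summation in $L$, this contributes $O(K^pN^{-10})$.

We turn to $g$. Put $h=1/N$ and $\delta_hg=g(\cdot+h)-g$. The symbol $\varphi(-\xi/N)/(e^{i\xi/N}-1)$ is bounded, so \eqref{dual} gives
\begin{align}\label{in2}
\Big\lVert P_N^-\int_{J_L}e^{i\sigma\partial_r^2}g\,d\sigma\Big\rVert_{L^2}\lesssim(L/N)^{3/4}\sup_{\sigma\in J_L}\norm{\delta_hg}_{L^1}.
\end{align}
The function $\delta_hg$ is supported in $[L/8,32L]$, and by \eqref{line}
\begin{align*}
|\delta_hg|\lesssim\big(V+V(\cdot+h)\big)|\delta_h\psi|+\frac hL\big(|f|+|f(\cdot+h)|\big).
\end{align*}
Apply \eqref{weak} with $b=\frac75(p-1)<q$, and apply Young's inequality to $\delta_h\psi=\mathbf 1_{[-h,0]}*\psi_r$. This gives
\begin{align*}
\norm{V}_{L^{7/5}([L/8,33L])}&\lesssim K^{p-1}L^{-9/7},\\
\norm{\delta_h\psi}_{L^{7/2}([L/8,32L])}&\lesssim h^{11/14}\cE^{1/2}L^{1/2-a}.
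\end{align*}
Together with \eqref{fL1}, these bounds yield
\begin{align*}
\norm{\delta_hg}_{L^1}\lesssim K^p\cE^{1/2}(NL)^{-11/14}L^{-a}.
\end{align*}
The right side of \eqref{in2} is thus $O(K^p\cE^{1/2}N^{-3/2-1/28}L^{-1/28-a})$. Summing in $L$ proves \eqref{in1}.

It remains to insert the cutoff $\omega$. For $N\geq32$ let $Q_N=\sum_{N/4\leq N'\leq4N}P^-_{N'}$, and denote its symbol by $q_N$. In Fourier variables, $P_N^-\omega(1-Q_N)$ has kernel a constant multiple of
\begin{align*}
\varphi(-\xi/N)\,\hat\omega(\xi-\xi')\,(1-q_N(\xi')).
\end{align*}
On its support $|\xi-\xi'|\gtrsim N+|\xi'|$, so all its Schwartz seminorms are $O(N^{-10})$. Since $\int_0^R|\psi|^2\lesssim K^2R^{3-2a}$ by \eqref{weak}, we obtain
\begin{align*}
\norm{P_N^-(\omega\psi)}_{L^2(\R)}\lesssim_\omega\norm{Q_N\psi}_{L^2((1,2))}+KN^{-10}.
\end{align*}
We use this and \eqref{in1} for $N\geq32\Lambda$. For the lower frequencies we use $\norm{\omega\psi}_{L^2}\lesssim_\omega K$. The lemma follows.
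\end{proof}

\subsection{The localized pseudoconformal identity}
Fix $t_1\in[0,T]$ and set
\begin{align*}
\tau=t-t_1+1,\quad z=(r+2i\tau\partial_r)\psi,\quad j=2\iIm(\bar\psi\psi_r),\quad W=\frac2{p+1}V|\psi|^2 .
\end{align*}
The operator $r+2i\tau\partial_r$ commutes with $i\partial_t+\partial_r^2$. Thus $iz_t+z_{rr}=Vz+2i\tau V_r\psi$, and
\begin{align*}
\partial_t|z|^2+2\partial_r\iIm(\bar zz_r)=4\tau V_r\iRe(\bar z\psi)=4\tau V_r\big(r|\psi|^2-\tau j\big).
\end{align*}
From $\partial_t|\psi|^2=-j_r$ and the formula for $V$ in \eqref{line}, we find
\begin{align*}
V_rj=\partial_r(Vj)+W_t,\qquad rV_r|\psi|^2=\frac{p-1}2\big(\partial_r(rW)-3W\big).
\end{align*}
Therefore
\begin{align}\label{pc}
\partial_t\big(|z|^2+4\tau^2W\big)+\partial_r\big(2\iIm(\bar zz_r)+4\tau^2Vj-2(p-1)\tau rW\big)=-(6p-14)\tau W .
\end{align}
These computations hold in the sense of distributions on the whole line, because $\psi,f\in C_tH^2(\R)$ and $V$, $rV_r$ are bounded.

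\subsection{Conclusion of the argument}
Let $J=[\max\{0,t_1-1\},t_1]$, so that $0\leq\tau\leq1$ on $J$, and define
\begin{align*}
H(t)=\int_0^\infty\chi(r)\big(|z|^2+4\tau^2W\big)\,dr .
\end{align*}
At the left endpoint of $J$, either $\tau=0$ or $t=0$. In both cases \eqref{weak} and \eqref{sob} give $H\lesssim K^{p+1}$ there. The density in \eqref{pc} is even in $r$ and the flux is odd, so on $J$
\begin{align}\label{Hprime}
H'\leq-2\int\zeta^2\iIm(\bar zz_r)\,dr+C\int_1^2\big(V|j|+W\big)\,dr .
\end{align}

Since $\zeta$ is real, Plancherel's theorem gives
\begin{align*}
-2\int\zeta^2\iIm(\bar zz_r)\,dr=-\frac1\pi\int\xi\,|\widehat{\zeta z}(\xi)|^2\,d\xi\leq C\norm{P_-(\zeta z)}_{H^{1/2}}^2 .
\end{align*}
We have $\zeta z=(r\zeta-2i\tau\zeta')\psi+2i\tau\partial_r(\zeta\psi)$. By Lemma \ref{lem-in} with $\omega=\zeta$, $r\zeta$ and $\zeta'$, the integral of the right side over $J$ is
\begin{align*}
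O\big(K^2\Lambda^3+K^{2p}\Lambda^{-2\beta}\cE\big).
\end{align*}

For the other terms in \eqref{Hprime}, note that $\norm{\psi}_{L^{p+1}((1,2))}\lesssim K$ by \eqref{weak}. The fundamental theorem of calculus then gives
\begin{align*}
\norm{\psi}_{L^\infty((1,2))}^{(p+3)/2}\lesssim\int_1^2|\psi|^{(p+1)/2}\big(|\psi|+|\psi_r|\big)\,dr\lesssim K^{(p+3)/2}\cE^{1/2}.
\end{align*}
Hence $\int_1^2W\lesssim K^{p+1}$ and, with all norms taken on $(1,2)$,
\begin{align*}
\int_1^2V|j|\,dr\lesssim\norm{\psi}_{L^\infty}^{(p-1)/2}\norm{\psi}_{L^{p+1}}^{(p+1)/2}\norm{\psi_r}_{L^2}\lesssim K^p\cE^{\frac{p+1}{p+3}}.
\end{align*}

At $t=t_1$ we have $\tau=1$, so $\int_0^1|\psi_r(t_1)|^2\lesssim H(t_1)+K^2$. The same estimates apply to every rescaling of $u$ and to every $t_1$. Taking the supremum, we arrive at
\begin{align*}
\cE\lesssim K^{p+1}+K^2\Lambda^3+K^{2p}\Lambda^{-2\beta}\cE+K^p\cE^{\frac{p+1}{p+3}}.
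\end{align*}
If $\Lambda$ is a sufficiently large power of $K$, the third term is absorbed by the left side. The fourth is sublinear in $\cE$. This gives \eqref{goal} and proves Proposition \ref{prop}. \qed

\section{Proof of Theorem \ref{thm}}\label{sec4}

Until Section \ref{sec-end} we assume only \eqref{hypK}.

\subsection{Preliminary construction}
For $r,R>0$, define the scale-invariant amplitudes
\begin{align*}
m(t,r)=r^{a-1}|\psi(t,r)|=r^a|u(t,r)|,\qquad\mu(t,R)=\max_{R/2\leq r\leq2R}m(t,r).
\end{align*}
Define $m_0$ and $\mu_0$ in the same way from $\psi_{\lin}$, for all $t\in\R$. By \eqref{goal} and \eqref{sob}, all four functions are bounded by $K^C$. Moreover, for $|r-r'|\leq r/2$,
\begin{align}\label{holder}
|m(t,r)-m(t',r')|\leq K^C\Big(\frac{|r-r'|}r+\frac{|t-t'|}{r^2}\Big)^{1/4},
\end{align}
and $m_0$ obeys the same bound.

To see this, rescale to $r=1$. Continuity in space follows from the local $H^1$ bound. If $\psi^h$ is a spatial mollification of $\psi$ at scale $h\leq1/4$, then on $[1/2,3/2]$ we have $|\psi-\psi^h|\leq K^Ch^{1/2}$ and, by \eqref{line}, $|\partial_t\psi^h|\leq K^Ch^{-3/2}$. Take $h=|t-t'|^{1/2}$ when this is at most $1/4$. Otherwise \eqref{holder} is trivial.

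The local energy bound also turns Duhamel's formula into an inequality with a positive kernel.

\begin{lemma}\label{lem-kernel}
There is $C_1>0$ such that, for $t\in[0,T]$ and $r>0$,
\begin{align}\label{kernel}
m(t,r)\leq m_0(t,r)+K^{C_1}\sum_R\int_0^t\kappa(r,R,\sigma)\,\mu(t-\sigma,R)^{p-1}\,d\sigma,
\end{align}
where $\kappa(r,R,\sigma)=r^{a-1}R^{-a}\sigma^{-1/2}\min\{1,rR/\sigma,r/R\}$. Furthermore,
\begin{align}\label{kint}
\int_0^\infty\kappa(r,R,\sigma)\,d\sigma\lesssim\min\big\{(R/r)^{1/2-a},(r/R)^a\big\}.
\end{align}
\end{lemma}

\begin{proof}
In \eqref{duh} write $f=\sum_Rg_R$, where $g_R(y)=\varphi(|y|/R)f(y)$. On the support of $g_R$ we have $V\lesssim\mu^{p-1}R^{-2}$, with $\mu=\mu(t-\sigma,R)$, and $|f_y|\lesssim V(|\psi_y|+|\psi|/R)$. Thus \eqref{goal} gives
\begin{align*}
\norm{g_R}_{L^1}+R\norm{g_R'}_{L^1}\leq K^C\mu^{p-1}R^{-a}.
\end{align*}
Since $g_R$ is odd,
\begin{align*}
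|e^{i\sigma\partial_r^2}g_R(r)|=(\pi\sigma)^{-1/2}\Big|\int_0^\infty e^{iy^2/4\sigma}\sin\Big(\frac{ry}{2\sigma}\Big)g_R(y)\,dy\Big| .
\end{align*}
The integral is at most $\min\{1,rR/\sigma\}\norm{g_R}_{L^1}$. After one integration by parts it is also bounded by
\begin{align*}
2\sigma\Big\lVert\partial_y\Big(\frac{\sin(ry/2\sigma)}y\,g_R\Big)\Big\rVert_{L^1}\lesssim\frac rR\big(\norm{g_R}_{L^1}+R\norm{g_R'}_{L^1}\big).
\end{align*}
This proves \eqref{kernel}. For \eqref{kint}, split the integral at $\sigma=R\max\{r,R\}$.
\end{proof}

We now fix $\eps\in(0,1)$ by
\begin{align}\label{eps}
K^{C_1}\eps^{p-2}=c_0,
\end{align}
where $c_0=c_0(p)>0$ is sufficiently small. Note that $\eps\geq K^{-C}$.

\subsection{Classification of points}
We call $(t,r)\in[0,T]\times(0,\infty)$ \emph{active} if $m(t,r)\geq\eps$, and \emph{exceptional} if $m_0(t,r)\geq\eps/2$. Given $\Gamma\geq2$, a \emph{chain} is a sequence $(t_j,r_j)_{j=0}^n$ of active points, with $n\geq0$, such that for $j<n$
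\begin{align}\label{chain}
\Gamma^{-1}\leq r_{j+1}/r_j\leq\Gamma,\qquad\Gamma^{-1}r_j^2\leq t_j-t_{j+1}\leq\Gamma r_j^2 .
\end{align}

\begin{lemma}\label{lem-chain}
One can choose $\Gamma\leq K^C$ so that every active point is the first point of a chain whose last point is exceptional.
\end{lemma}

\begin{proof}
Suppose that $(t,r)$ is active but not exceptional. For $G\geq2$, let $\Omega$ be the set of $(R,\sigma)$ with
\begin{align*}
G^{-1}\leq R/r\leq G,\qquad G^{-2}\leq\sigma/r^2\leq G^4 .
\end{align*}
The total mass of $\kappa$ outside $\Omega$ is $O(G^{-a}+G^{a-1/2})$. Indeed, \eqref{kint} handles the excluded values of $R$. For the remaining $R$, the excluded small and large values of $\sigma$ contribute $O(G^{a-1})$ and $O(G^{-1})$, respectively.

Take $G$ to be a large power of $K$. Then the complement of $\Omega$ contributes at most $\eps/8$ to \eqref{kernel}. If $\mu(t-\sigma,R)<\eps$ for all $(R,\sigma)\in\Omega$ with $\sigma\leq t$, then $\Omega$ contributes at most $CK^{C_1}\eps^{p-1}\leq\eps/8$. This would give $m(t,r)<\eps$, a contradiction. There is therefore an active point related to $(t,r)$ by \eqref{chain}, with $\Gamma=G^4$.

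Repeat this step until an exceptional point is reached. The process terminates: $u$ is bounded on $[0,T]\times\R^3$, so the radii of active points are bounded below, and hence so are the time steps.
\end{proof}

We fix this value of $\Gamma$. By \eqref{holder} there is $\theta$, with $K^{-C}\leq\theta\leq\Gamma^{-1}$, such that
\begin{align}\label{persist}
|m(t,r)-m(t',r')|\leq\eps/4\quad\text{whenever}\quad|r-r'|\leq\theta r,\ \ |t-t'|\leq\theta r^2,
\end{align}
and likewise for $m_0$.

\subsection{Morawetz control}
Inserting Proposition \ref{prop} into \eqref{mass0} and \eqref{mor0} gives
\begin{align}
|\partial_tM(t,R)|&\leq K^CR^{-1/2-a},\label{mass}\\
\int_I\int_{B(0,R)}\frac{|u|^{p+1}}{|x|}&\leq K^CR^{2-2a}\qquad\text{if }|I|\leq R^2 .\label{mor}
\end{align}

\begin{lemma}\label{lem-mor}
If all radii in a chain are at most $\rho$, then $t_0-t_n\leq K^C\rho^2$.
\end{lemma}

\begin{proof}
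Put $D=t_0-t_n$. For $j<n$, the sets
\begin{align*}
\big\{(t,x):t_j-\theta r_j^2<t<t_j,\ \big||x|-r_j\big|<\theta r_j\big\}
\end{align*}
are disjoint, and $|u|\gtrsim\eps r_j^{-a}$ on the $j$th one by \eqref{persist}. Apply \eqref{mor} with $I=[t_n,t_0]$ and $R=2\rho+D^{1/2}$. Since $a(p+1)=2+2a$, we get
\begin{align*}
\sum_{j<n}r_j^{2-2a}\leq K^C(\rho^2+D)^{1-a}.
\end{align*}
Thus $D\leq\Gamma\sum_{j<n}r_j^2\leq K^C\rho^{2a}(\rho^2+D)^{1-a}$, which implies the claim.
\end{proof}

\subsection{Concentration bound}
The scales visited by a chain can be detected simultaneously, at a single time.

\begin{proposition}\label{prop-conc}
Let $(t_*,r_*)$ be either endpoint of a chain whose largest radius is $r_{\max}$. Let $t\in[0,T]$ and $\rho_0=\max\{r_*,|t-t_*|^{1/2}\}$. Then, for $2\leq\ell<\infty$,
\begin{align*}
\log(r_{\max}/\rho_0)\leq K^{C\ell}\norm{u(t)}_{L^{q,\ell}}^\ell .
\end{align*}
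\end{proposition}

\begin{proof}
We may assume $\rho_0<r_{\max}$. Given $\rho\in[\rho_0,r_{\max}]$, follow the chain from $(t_*,r_*)$ to the first point $(t_k,r_k)$ with $r_k\geq\rho$. All radii encountered, including $r_k$, are at most $\Gamma\rho$. Lemma \ref{lem-mor} therefore gives $|t-t_k|\leq K^C\rho^2$.

By \eqref{persist}, $M(t_k,\Lambda\rho)\geq K^{-C}\rho^{3/2-a}$ for all $\Lambda\geq2\Gamma$. On the other hand, \eqref{mass} gives
\begin{align*}
|M(t,\Lambda\rho)-M(t_k,\Lambda\rho)|\leq K^C\Lambda^{-1/2-a}\rho^{3/2-a}.
\end{align*}
Taking $\Lambda$ to be a large power of $K$, we obtain
\begin{align*}
\int_{B(0,2\Lambda\rho)}|u(t)|^2\geq\alpha\rho^{3-2a},
\end{align*}
where $\alpha\geq K^{-C}$ and $\Lambda$ are independent of $\rho$.

Let $\lambda=c\,\alpha^{1/2}\Lambda^{-3/2}\rho^{-a}$, with $c>0$ a small absolute constant. Then the set $S_\lambda=\{|u(t)|>\lambda\}$ satisfies $\int_{S_\lambda}|u(t)|^2\geq\frac\alpha2\rho^{3-2a}$. By \eqref{weak} with $b=2$, this forces $|S_\lambda|\geq K^{-C}\rho^3$, that is,
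\begin{align*}
\lambda|S_\lambda|^{1/q}\geq K^{-C}.
\end{align*}
Raise this to the power $\ell$ and integrate against $d\lambda/\lambda$, as $\rho$ ranges over $[\rho_0,r_{\max}]$.
\end{proof}

We will also use the fact that large values of $u$ require active points of small radius. Put $A_0=\norm{e^{it\Delta}u_0}_{L^\infty_{t,x}}\lesssim\norm{u_0}_{H^2}$.

\begin{lemma}\label{lem-sup}
If every active point has radius at least $\rho$, then
\begin{align*}
\norm{u}_{L^\infty([0,T]\times\R^3)}\leq2A_0+K^C\rho^{-a}.
\end{align*}
\end{lemma}

\begin{proof}
Denote the left side by $A$; it is finite. Dividing \eqref{kernel} by $r^a$ and using \eqref{kint}, we get
\begin{align*}
A\leq A_0+CK^{C_1}\sum_RR^{-a}\sup_t\mu(t,R)^{p-1}.
\end{align*}
For $R<\rho/2$ we have $\mu\leq\min\{\eps,A(2R)^a\}$, so these terms of the series add up to $O(\eps^{p-2}A)$. The others add up to at most $K^C\rho^{-a}$. Now use \eqref{eps}.
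\end{proof}

\subsection{Conclusion of the argument}\label{sec-end}
Assume the hypotheses of Theorem \ref{thm}. Constants may now depend on $\ell$, and \eqref{hypK} holds with $K=CE$.

Apply Proposition \ref{prop-conc}, with $t=t_*$, at both ends of the chain given by Lemma \ref{lem-chain}. Then apply Lemma \ref{lem-mor} with $\rho=r_{\max}$. We find $B\leq\exp(K^C)$ such that for each active point $(t,r)$ there is an exceptional point $(t',r')$ with
\begin{align}\label{near}
B^{-1}\leq r/r'\leq B,\qquad|t-t'|\leq B(r')^2 .
\end{align}
Exceptional points satisfy $(r')^a\geq\eps/(2A_0)$. Thus \eqref{main2} follows from Lemma \ref{lem-sup}.

To prove \eqref{main1}, introduce the norm
\begin{align*}
\norm{\nu}_Z=\Big(\sum_RR^{-2}\int|\nu(t,R)|^{q_*}\,dt\Big)^{1/q_*},
\end{align*}
and extend $\mu$ by zero for $t\notin[0,T]$. Since $aq_*=5$, we have
\begin{align*}
\norm{u}_{L^{q_*}([0,T]\times\R^3)}\lesssim\norm{\mu}_Z .
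\end{align*}
The right side is finite, because $u$ and $\psi$ are bounded.

We first estimate $\mu_0$. Let $P_N$ have symbol $\varphi(|\xi|/N)$. Interpolating between \eqref{linear} and Bernstein's inequality gives
\begin{align*}
\norm{P_N\psi_{\lin}}_{L_t^{q_*}L_r^\infty}\lesssim N^{3/q_*-1}\norm{P_N\psi_0}_{\dot H^{s_c}}.
\end{align*}
As $P_N\psi_{\lin}$ is odd, $|P_N\psi_{\lin}(t,r)|\lesssim\min\{Nr,1\}\norm{P_N\psi_{\lin}(t)}_{L^\infty}$. Consequently
\begin{align*}
R^{-2/q_*}\norm{\mu_0(\cdot,R)}_{L^{q_*}_t}\lesssim\sum_N\min\big\{(NR)^{3/q_*},(NR)^{3/q_*-1}\big\}\norm{P_N\psi_0}_{\dot H^{s_c}},
\end{align*}
and Young's inequality for sequences yields $\norm{\mu_0}_Z\lesssim K$.

Next, tile the half-plane by the boxes $[kR^2,(k+1)R^2]\times[R,2R]$, with $k\in\mathbb Z$ and $R$ dyadic. By \eqref{persist}, each box containing an exceptional point contributes at least $\theta(\eps/4)^{q_*}$ to $\norm{\mu_0}_Z^{q_*}$. There are thus at most $K^C$ such boxes. If $\mu(t,R)\geq\eps$, then by \eqref{near} one of these boxes, with parameters $k'$ and $R'$, satisfies
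\begin{align*}
B^{-1}\lesssim R/R'\lesssim B,\qquad |t-k'(R')^2|\lesssim B(R')^2 .
\end{align*}
It follows that
\begin{align*}
\norm{\mathbf 1_{\{\mu\geq\eps\}}}_Z^{q_*}=\sum_RR^{-2}\big|\{t:\mu(t,R)\geq\eps\}\big|\leq K^CB^3 .
\end{align*}

Finally, take the maximum of \eqref{kernel} over $r\in[R'/2,2R']$ and apply Young's inequality in $t$. By \eqref{kint}, the resulting operator acts on the sequence $R^{-2/q_*}\norm{\mu(\cdot,R)^{p-1}}_{L_t^{q_*}}$ through a matrix bounded by a multiple of
\begin{align*}
(R/R')^{2a/5}\min\big\{(R/R')^{1/2-a},(R'/R)^a\big\}.
\end{align*}
This decays geometrically away from the diagonal. Using also
\begin{align*}
\mu^{p-1}\leq\eps^{p-2}\mu+K^C\mathbf 1_{\{\mu\geq\eps\}},
\end{align*}
we conclude that
\begin{align*}
\norm{\mu}_Z\leq\norm{\mu_0}_Z+CK^{C_1}\norm{\mu^{p-1}}_Z\leq CK+Cc_0\norm{\mu}_Z+K^CB^{3/q_*}.
\end{align*}
The constant multiplying $c_0$ depends only on $p$, so that term can be absorbed. This proves \eqref{main1} and completes the proof of Theorem \ref{thm}. \qed

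\section{Proof of Corollaries \ref{cor1} and \ref{cor2}: criteria below scaling and rates}\label{sec5}

Throughout this section $u_0\in H^2$ is radial, and we use Theorem \ref{thm} with $\ell=q$. Set
\begin{align*}
A(t)=e+\norm{u}_{L^\infty([0,t]\times\R^3)},\qquad Y(t)=\sup_{0\leq s\leq t}\norm{u(s)}_{L^q}.
\end{align*}
Both functions are continuous on $[0,T_+)$, and \eqref{main2} gives
\begin{align}\label{AY}
\log A(t)\leq C_2\big(1+\norm{u_0}_{H^2}+Y(t)\big)^{C_2}
\end{align}
for some $C_2=C_2(p)$.

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorem \ref{thm}, it is enough to bound $Y$. In case (i) we have $Y^q\lesssim_u(\log A)^\gamma$. If $\gamma<q/C_2$, this and \eqref{AY} show that $A$ is bounded, and hence so is $Y$.

In case (ii) we have $Y^q\leq E^{q-\delta}A^\delta$. As long as $\log A(t)\leq1/\delta$, it follows that $Y(t)\leq2E$. Then \eqref{AY} gives the better bound $\log A(t)\leq1/(2\delta)$, provided $\delta\leq E^{-C}$ with $C$ large. The better bound holds at $t=0$ by Sobolev embedding, so by continuity it holds for all $t<T_+$.
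\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We first show that $A$ grows at least like a power. Hardy's inequality on $\R$ and conservation of energy give
\begin{align*}
\norm{f_r(s)}_{L^1}\lesssim A(s)^{p-2}\norm{\psi/r}_{L^2}\big(\norm{\psi_r}_{L^2}+\norm{\psi/r}_{L^2}\big)\lesssim_{u_0}A(s)^{p-2}.
\end{align*}
Also $\norm{u}_{L^\infty}\leq\norm{\psi_r}_{L^\infty}$. By \eqref{duh} and the one-dimensional dispersive estimate, there is therefore $C_u\geq1$ such that
\begin{align*}
A(t')\leq C_u\big(A(t)^{p-2}+(t'-t)^{1/2}A(t')^{p-2}\big),\qquad t\leq t'<T_+ .
\end{align*}
Since $A$ is unbounded, we can choose $t'$ with $A(t')=2C_uA(t)^{p-2}$. This yields
\begin{align*}
(T_+-t)^{1/2}\gtrsim_uA(t)^{-(p-2)(p-3)}.
\end{align*}
The first assertion now follows from \eqref{AY}, for any $c<1/C_2$.

For the second, choose $K$ so that \eqref{hypK} holds for every $T<T_+$. By Lemma \ref{lem-sup} there are active points $(t_n,r_n)$ with $r_n\to0$, and necessarily $t_n\to T_+$. Each begins a chain that ends at an exceptional point, so that $r_{\max}\geq\rho_1:=(\eps/(2A_0))^{1/a}$. Fix $t<T_+$, apply Proposition \ref{prop-conc}, and let $n\to\infty$. We obtain
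\begin{align*}
\log\frac{\rho_1}{(T_+-t)^{1/2}}\leq K^C\norm{u(t)}_{L^q}^q ,
\end{align*}
as required.
\end{proof}

\begin{remark}[Sharpness]\label{rem-sharp}
Let $p=27$ and write $\tau=T_+-t$. The radial solution constructed in \cite[Theorem 1.1 and Section 1.2]{BCGS} has data in $C_c^\infty$ and blows up at a finite time $T_+$. Its rescaling $\tau^{a/2}u(t,\tau^{1/2}\cdot)$ stays bounded in $\dot H^s\cap\dot H^k$ for some $s<3/2$ and some large $k$. In particular,
\begin{align*}
|u|\lesssim\tau^{-a/2},\qquad
\big|\partial_t|u|\big|\leq|\Delta u|\lesssim r^{-1}\norm{u}_{\dot H^2}^{1/2}\norm{u}_{\dot H^3}^{1/2}\lesssim r^{-1}\tau^{-(1+a)/2}.
\end{align*}
For $r^2\leq T_+$, use the first bound up to the time when $\tau=r^2$, and integrate the second afterwards. This gives
\begin{align*}
|u(t,r)|\lesssim(r+\tau^{1/2})^{-a}.
\end{align*}
In the region $r^2\geq T_+$, the conservation laws and radial symmetry bound $u$ in $L^2\cap L^\infty$.

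Hence $u$ is bounded in $L^{q,\infty}$ and in $L^b$ for every $2\leq b<q$. The integral in Corollary \ref{cor1}(i) is bounded for every $\gamma>1$, and $\norm{u(t)}_{L^q}^q\lesssim1+|\log\tau|$.
\end{remark}

\end{document}
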